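\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}

\title{Offline Dynamic Distances in Minor-Free Digraphs:\\ Subpolynomial Time via Bootstrapped Hub Labels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bringmann, K\"unnemann and Nusser reduced the discrete Fr\'echet distance under translation to reachability in a directed grid that undergoes a known sequence of updates. They solved this offline problem in time $\tO(n^{1/3})$ per update on grids with $n$ vertices. For general planar digraphs, the best published offline bounds are $O(n^{0.49})$ per operation for reachability and $\tO(\sqrt n)$ for distances, exact or approximate. For digraphs that exclude a fixed minor, we are not aware of even a static approximate distance oracle with near-linear size and polylogarithmic query time.

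We show that $(1+\eps)$-approximate distances in weighted digraphs that exclude a fixed minor can be maintained offline in amortized time $n^{o(1)}$ per update and query. It suffices that the deletion time of an edge is announced when the edge is inserted, so the result also covers the online incremental setting. In the static case we compute $(1+\eps)$-approximate hub labels of polylogarithmic size in near-linear time. This extends Thorup's oracle from planar digraphs to every proper minor-closed class. Our algorithm is randomized and uses no embedding, no separator theorem and no structure theorem.
\end{abstract}

\section{Introduction}

\paragraph{Offline dynamic reachability.}
When a dynamic graph algorithm serves as a subroutine of a static algorithm, its updates are often known in advance. An \emph{offline} algorithm then suffices. A prominent example is the discrete Fr\'echet distance under translation. As one curve moves through the plane, the pairs of close vertices form a changing subgraph of a directed grid, and one has to track whether one corner reaches the opposite corner. Bringmann, K\"unnemann and Nusser~\cite{BKN21} did this in amortized time $\tO(n^{1/3})$ per update for grids with $n$ vertices.\footnote{The notation $\tO$ suppresses polylogarithmic factors.} They asked about the remaining gap to their lower bound for curves, and they proposed a broader study of offline problems.

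Beyond grids, progress has been slow. Reachability in planar digraphs can be maintained in time $\tO(n^{2/3})$ per operation~\cite{Sub93}, and in time $\tO(\sqrt n)$ if the embedding is fixed~\cite{DS07}. Only recently, Karczmarz and W{\l}odarczyk~\cite{KW26} passed the square root in the offline setting, with time $O(n^{0.49})$.

\paragraph{Distances and excluded minors.}
Less is known for distances. Das, Probst Gutenberg and Wulff-Nilsen~\cite{DPW22} maintain exact distances in planar digraphs offline in time $\tO(\sqrt n)$. Abboud and Dahlgaard~\cite{AD16} reduce min-plus matrix multiplication to this problem, so subpolynomial time seems to require approximation. For \emph{undirected} planar graphs, $(1+\eps)$-approximate distances can indeed be maintained in time $n^{o(1)}$~\cite{FGPP24}. For directed planar graphs, approximation has not led to any such gain.

For digraphs that exclude a fixed minor, even the static problem is open to our knowledge. Approximate distance oracles of near-linear size are known for planar digraphs~\cite{Tho04} and for undirected minor-free graphs~\cite{AG06}. The oracles with polylogarithmic query time that we know for minor-free digraphs are exact, but have size $n^{2-c}$ for a small constant $c$ that depends on the minor~\cite{LW24,KZ25}.

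\paragraph{Our contribution.}
We solve the offline problem in subpolynomial time for approximate distances and for every excluded minor. Consider digraphs with $n$ vertices and edge lengths in $\{0,\dots,W\}$ whose underlying undirected graph has no $K_t$ minor. Throughout the paper, let
\[ \kappa := t\log(nW)/\eps. \]

\begin{thm}\label{thm:dynamic}
Let a digraph undergo edge insertions and deletions, and let it be $K_t$-minor-free at all times. Suppose that the deletion time of each edge is known when the edge appears. There is a randomized data structure that answers distance queries within a factor $1+\eps$, and that handles $m$ initial edges and $U$ updates and queries in total time
\[ (m+U)\cdot \kappa^{O(1)}\cdot 2^{O(\sqrt{\log n\,\log \kappa})}. \]
For polynomially many operations, all answers are correct with high probability.
\end{thm}

For fixed $t$ and $\eps$ and polynomial $W$, this is $2^{O(\sqrt{\log n\log\log n})}=n^{o(1)}$ per operation. Insertions and queries may be chosen online and adaptively. The theorem thus covers both the offline and the incremental setting. It improves the bounds of~\cite{BKN21,KW26} for reachability, and the bound of~\cite{DPW22} when approximate answers suffice.

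Our second result is the static case. In a \emph{hub labeling}~\cite{CHKZ03}, each vertex stores the lengths of walks to and from a few vertices, its hubs. A distance is estimated by the shortest route through a common hub.

\begin{thm}\label{thm:static}
For a $K_t$-minor-free digraph with $m$ edges, one can compute in time $(n+m)\kappa^{O(1)}$ a hub labeling with $\kappa^{O(1)}$ hubs per vertex that, with high probability, approximates all distances within a factor $1+\eps$.
\end{thm}

Joining each vertex to its hubs gives a set of $n\kappa^{O(1)}$ shortcuts that approximates every distance by two edges. Doing so for $k$ terminals only gives an emulator with $k\kappa^{O(1)}$ edges for their distances.

Theorem~\ref{thm:dynamic} also applies to the problem on curves from which we started. Since it handles lengths, it allows outliers. A \emph{violation} of a traversal is a visited pair of vertices at distance more than a given threshold.

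\begin{cor}\label{cor:curves}
Let two curves with $n$ vertices in general position in the plane, a threshold and a constant $\eps>0$ be given. The least number of violations, over all translations and traversals, can be approximated within a factor $1+\eps$ in time $n^{4+o(1)}$. The discrete Fr\'echet distance under translation can be computed exactly within the same time. Both algorithms succeed with high probability.
\end{cor}

The exponent $4$ matches the lower bound of~\cite{BKN21} under the $4$-Orthogonal Vectors Hypothesis.\footnote{That bound is usually quoted under the Strong Exponential Time Hypothesis, whose refutation was announced in October 2026; see the account in~\cite{Chu26}. The reduction of~\cite{BKN21} needs only the $4$-OV Hypothesis. Our theorems use no hardness assumption.} We do not obtain a data structure for deletions that arrive unannounced.

\subsection{Technical Overview}

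\paragraph{Previous algorithms.}
Offline algorithms divide time into intervals. During an interval, only $k$ vertices are incident to changing edges, and one replaces the graph by a small graph that preserves the distances among these terminals. For planar digraphs, Thorup's oracle provides such a graph with $\tO(k)$ edges. However, that graph is not planar, so the step cannot be repeated on shorter intervals. Insisting on a minor of the input restores planarity, but forces size $\Omega(k^2)$ even for reachability~\cite{GHP20}.

\paragraph{Intuition.}
We accept that the small graph has no good structure of its own. We only remember that each of its edges stands for a walk in the original graph. If the small graph is well connected, then the excluded minor forces many of these walks to intersect. A walk that meets many others is useful, since all of them can be rerouted along it.

\paragraph{Our algorithm.}
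We maintain a hub labeling whose labels are computed on demand. The key operation extends such a labeling to a batch of new edges, in time proportional to the size of the batch rather than the size of the graph. It increases the cost of a label by a factor $\kappa^{O(1)}$. We can therefore afford about $\sqrt{\log n/\log\kappa}$ nested batches, which is what Theorem~\ref{thm:dynamic} needs. The extension has three ingredients.

\emph{Ingredient 1: One scale at a time.}
Suppose that the labels are accurate for distances up to $D/2$. A shortest path of length at most $D$ can then be replaced by five stored walks. We cut all stored walks into \emph{pieces} that are much shorter than $D$. In the resulting \emph{piece graph}, we only have to serve paths with polylogarithmically many pieces.

\emph{Ingredient 2: Finding intersections with the old labels.}
A piece may have polynomially many edges, so we cannot scan two pieces for a common vertex. But pieces are short, and the labels are already accurate for short distances. A binary search with distance queries therefore finds a short detour from one piece through the other whenever the two intersect. This is the bootstrapping step.

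\emph{Ingredient 3: Sampling the walks that carry hubs.}
We partition the piece graph into clusters with shallow spanning trees. In each cluster we sample a few root paths, place hubs on their pieces, and delete all pieces that meet them. Each surviving piece then meets only a tiny fraction of all root paths of the tree. This yields the central fact (Lemma~\ref{lem:progress}):
\begin{center}
\emph{If half of a cluster stays together for $t$ rounds, then the original graph has a $K_t$ minor.}
\end{center}
Hence all pieces are gone after $O(t\log n)$ rounds. With constant probability, a path with few pieces is still inside one cluster when its first piece is deleted, and at that moment it receives a hub.

\subsection{Further related work}

\paragraph{On dynamic planar graphs.}
Exact distances can be maintained online in time $\tO(n^{2/3})$~\cite{FR06}. The subpolynomial bound for undirected planar graphs~\cite{FGPP24} builds on planar emulators of near-linear size~\cite{CKT22}. The work closest to ours is~\cite{KW26}, which also iterates on non-planar emulators. It keeps their VC dimension bounded, whereas we keep walks that realize their edges.

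\paragraph{On the origin of the techniques.}
Recursion over time intervals is standard for offline problems~\cite{Epp94,CGHPS20}. Attaching a vertex to the first position that it can reach on a directed path is due to Thorup~\cite{Tho04}. Handling distance scales in increasing order comes from hopset constructions~\cite{Coh00}, and our partitions use random ball growing~\cite{Bar96}. Building a clique minor from successive search trees follows the spirit of~\cite{AST90,KPR93}. The principle that an excluded minor forces paths to intersect appears in~\cite{BLR10,Lee17}. What is new here is the sampling argument for implicitly given walks, and its combination with the bootstrapped intersection test.

\subsection{Organization}
Section~\ref{sec:prelim} fixes notation and tools. Section~\ref{sec:algo} states the extension lemma and derives our results from it. Section~\ref{sec:extend} reduces the extension lemma to a problem on paths with few pieces, which Section~\ref{sec:hops} solves.

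\section{Preliminaries}\label{sec:prelim}

We assume $n,W\ge2$, $t\ge3$ and $0<\eps\le1$. The symbol $\log$ denotes the binary logarithm. We work on a word RAM on which lengths fit into $O(1)$ words. \emph{With high probability} means with probability at least $1-(nW)^{-c}$, for a constant $c$ of our choice.

\subsection{Graphs, walks, and minors}

The input digraphs share a vertex set $V$ of size $n$. They have no loops and at most one edge per ordered pair. A \emph{$K_t$ minor} consists of $t$ disjoint vertex sets that are connected and pairwise adjacent in the underlying undirected graph. We write $d_G$ for distances in $G$, $|P|$ for the length of a walk $P$, and $P\circ P'$ for concatenation. A \emph{trivial} walk has one vertex and no edge.

We may assume that all lengths are positive. Otherwise, replace each length $w$ by $\lceil 2n/\eps\rceil w+1$ and use accuracy $\eps/3$. This changes $\kappa$ only polynomially. If the original distance is $d$, then the walk that we find has original length at most $(1+\eps/3)(d+\eps/2)$. This is less than $1$ for $d=0$, and at most $(1+\eps)d$ for $d\ge1$. We report the original length of the walk.

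We store every walk as a persistent balanced tree over its edges, with edge counts and length sums at the inner nodes~\cite{DSST89}. This supports concatenation, extraction of a subwalk, access to the $i$-th vertex, and finding the longest prefix of at most a given length. Each operation takes time logarithmic in the number of edges and leaves its arguments intact. A walk is passed around as a pointer. All our walks have length $O(nW)$, so each operation takes time $O(\log(nW))$.

\subsection{Hub labelings}

A \emph{label} of a vertex $v$ consists of a set $\cL^+(v)$ of walks that start at $v$ and a set $\cL^-(v)$ of walks that end at $v$. The other end of such a walk is its \emph{hub}. We always keep only one shortest walk per hub in each set, and we sort the sets by hubs. In particular, each set has at most $n$ walks. Define
\[ d_\cL(u,v):=\min\bigl\{|P|+|P'| : P\in\cL^+(u)\text{ and }P'\in\cL^-(v)\text{ have the same hub}\bigr\}, \]
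where $\min\emptyset=\infty$. This value is never smaller than the true distance.

\begin{defn}
A \emph{labeling} $\cL$ of $G$ gives each vertex a label that consists of walks in $G$ of length at most $2nW$. It has \emph{stretch} $\alpha\ge1$ if $d_\cL(u,v)\le\alpha\, d_G(u,v)$ for all $u,v$. It has \emph{access time} $q$ if it is given by a deterministic procedure that outputs the label of any vertex in time $q$.
\end{defn}

With access time $q$, every label has at most $q$ walks, and $d_\cL(u,v)$ can be computed in time $O(q)$. Trivial walks give a labeling of the edgeless graph with stretch $1$ and constant access time. We call it the \emph{trivial labeling}.

\subsection{Low-diameter partitions}

\begin{lem}\label{lem:ldd}
Let $0<\beta<1$ and $\Lambda:=\lceil(2/\beta)\ln(2N/\beta)\rceil$. An undirected graph with at most $N$ nodes can be partitioned in linear time into clusters, each with a rooted spanning tree of depth at most $\Lambda$, such that each edge joins different clusters with probability at most $\beta$.
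\end{lem}
\begin{proof}
Grow a ball by breadth-first search from any remaining node. Before adding a layer, stop with probability $\beta/2$. Also stop at depth $\Lambda$ or when the next layer is empty. Remove the ball as a cluster and repeat.

First ignore the depth limit, and consider the first moment at which an endpoint of a given edge joins a ball. The edge is cut only if the very next coin says stop, which has probability $\beta/2$. The depth limit changes the process with probability at most $N(1-\beta/2)^\Lambda\le\beta/2$.
\end{proof}

\section{Algorithm: Reduction to Batched Insertions}\label{sec:algo}

All our results follow from the next lemma, which we prove in Sections~\ref{sec:extend} and~\ref{sec:hops}.

\begin{lem}[Extension]\label{lem:extend}
Let $\cL$ be a labeling of $G$ with stretch $\alpha$ and access time $q$. Let $F$ be a nonempty set of new edges such that $G':=G+F$ is $K_t$-minor-free. Let $\zeta>0$ satisfy $\alpha(1+\zeta)\le2$, and write $\kappa_\zeta:=t\log(nW)/\zeta$. Without modifying $\cL$, we can compute in time $|F|\,q^2\kappa_\zeta^{O(1)}$ a labeling of $G'$ with access time $q\,\kappa_\zeta^{O(1)}$. With high probability, it has stretch $\alpha(1+\zeta)$. Both time bounds hold even if $\cL$ does not have the promised stretch.
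\end{lem}

If $F$ is empty, we simply keep $\cL$. Note that the running time does not depend polynomially on $n$.

\subsection{Static labels}

\begin{proof}[Proof of Theorem~\ref{thm:static}]
Apply Lemma~\ref{lem:extend} to the trivial labeling, with $F$ the set of all edges and $\zeta=\eps$. Then evaluate the labels of all vertices.
\end{proof}

\subsection{Solving the offline problem}

\begin{proof}[Proof of Theorem~\ref{thm:dynamic}]
We measure time by the number of updates performed. Set
\[ \ell:=\bigl\lceil\sqrt{\log n/\log\kappa}\,\bigr\rceil,\qquad b:=\lceil n^{2/\ell}\rceil,\qquad \zeta:=\frac{\eps}{2(\ell+1)}. \]
Divide time into phases of $b^\ell\ge n^2$ steps. For each phase, consider the complete $b$-ary tree of depth $\ell$ whose leaves are the steps of the phase. We identify a tree node with the interval of its leaves.

The lifetime of an edge within a phase is a disjoint union of at most $2b(\ell+1)$ tree nodes $I$. We add the edge to a list $F_I$ for each of these nodes. We do so when the edge is inserted, or at the start of the phase if it is already present. Let $G_I$ consist of the edges in the lists of $I$ and its ancestors. All edges of $G_I$ are present throughout $I$. Hence $G_I$ is $K_t$-minor-free, and $F_I$ is completely known when $I$ begins. If $I$ is a leaf, then $G_I$ is the current graph.

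When $I$ begins, we apply Lemma~\ref{lem:extend} with parameter $\zeta$ to $F_I$ and the labeling of the parent of $I$. For the root we start from the trivial labeling. Queries are answered with the labeling of the current leaf.

If all calls succeed, every labeling has stretch at most $(1+\zeta)^{\ell+1}\le e^{\eps/2}\le1+\eps\le2$. Each call uses fresh random bits, and its guarantee covers all pairs of vertices. A union bound over the calls thus proves correctness, also for adaptively chosen operations.

Since $\kappa_\zeta=\kappa^{O(1)}$, all access times are $\kappa^{O(\ell)}$. A query therefore takes time $\kappa^{O(\ell)}$, and a node $I$ takes time $(1+|F_I|)\kappa^{O(\ell)}$. At most $\ell+1$ nodes begin at each step. Every phase but the first starts with at most $n^2$ edges, which we charge to the updates of the previous phase. The lists thus have total size $O((m+U)b\ell)$. The total time is $(m+U)\,b\,\kappa^{O(\ell)}$, which is the claimed bound.
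\end{proof}

\subsection{Curves under translation}

Let $\pi,\sigma$ be curves with $n$ vertices, and let $\delta>0$. For a translation $\tau$, let $M^\tau$ be the $0$-$1$ matrix with $M^\tau_{i,j}=1$ if and only if $\|\pi_i-\sigma_j-\tau\|\le\delta$. A \emph{traversal} is a path from $(1,1)$ to $(n,n)$ with steps $(1,0)$, $(0,1)$ and $(1,1)$. The \emph{cost} of a matrix is the least number of $0$-entries on a traversal. So the cost of $M^\tau$ is the least number of violations, and it is zero exactly when the discrete Fr\'echet distance of $\pi$ and $\sigma+\tau$ is at most $\delta$.

\begin{lem}[{\cite[Sections 3.1 and 3.3]{BKN21}}]\label{lem:bkn}
Let the curves be in general position.
\begin{enumerate}
\item[(a)] In time $O(n^4)$ one can compute a sequence of $O(n^4)$ single-entry updates to the zero matrix with two properties. Every matrix in the sequence is entrywise at most some $M^\tau$, and every $M^\tau$ is entrywise at most some matrix in the sequence.
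\item[(b)] If one can decide in time $T$ whether the discrete Fr\'echet distance under translation is at most a given $\delta$, then one can compute it in time $O((n^4+T)\log n)$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Corollary~\ref{cor:curves}]
The cost of a matrix cannot increase when entries are raised. By part~(a), the least cost in the sequence therefore equals the least cost of any $M^\tau$.

Take the directed grid with the three kinds of steps, and add a source with an edge to $(1,1)$. This graph is planar and hence $K_5$-minor-free. For the current matrix $M$, give each edge into $(i,j)$ the length $1-M_{i,j}$. The distance from the source to $(n,n)$ is then the cost of $M$. An update of $M$ changes at most three lengths, each by a deletion and an insertion. Theorem~\ref{thm:dynamic} thus approximates all costs in time $n^{4+o(1)}$. In particular it decides whether the least cost is zero, and part~(b) gives the second claim.
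\end{proof}

\section{Extending a Hub Labeling}\label{sec:extend}

This section proves Lemma~\ref{lem:extend}, apart from one lemma that we defer to Section~\ref{sec:hops}. We first show that it suffices to compute labels for a small set of \emph{portals}. We then define piece graphs and build the portal labels scale by scale.

\subsection{Portals}

Let $T$ be the set of endpoints of the edges in $F$. Let the set $X$ of portals consist of $T$ and all hubs in the labels of vertices in $T$. We define a directed multigraph $B$ on $X$. It contains the edges of $F$. It also contains one edge for each walk in the label of a vertex in $T$, with the same endpoints and length. So each edge of $B$ stands for a walk in $G'$. The graph $B$ has size $O(|F|q)$, and also size $O(n^2)$.

A \emph{portal labeling} $\cM$ gives each portal a label that consists of walks in $G'$. Its hubs may be arbitrary vertices. We call it \emph{$(\lambda,D)$-accurate} if
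\[ d_\cM(x,y)\le\lambda\, d_B(x,y)\qquad\text{for all }x,y\in X\text{ with }d_B(x,y)\le D. \]
We compose $\cL$ and $\cM$ into a labeling $\cL*\cM$ of $G'$ by
\begin{align*}
(\cL*\cM)^+(v)&:=\cL^+(v)\cup\{P\circ P' : P\in\cL^+(v)\text{ has hub }x\in X,\ P'\in\cM^+(x)\},\\
(\cL*\cM)^-(v)&:=\cL^-(v)\cup\{P'\circ P : P\in\cL^-(v)\text{ has hub }y\in X,\ P'\in\cM^-(y)\},
\end{align*}
where walks longer than $2nW$ are discarded. If $\cM$ is stored explicitly with at most $\mu$ walks per label, then $\cL*\cM$ has access time $O(q\mu\log(nW))$.

\begin{lem}\label{lem:compose}
Let $\cM$ be $(\lambda,D)$-accurate with $1\le\lambda\le1+\zeta$. Then $d_{\cL*\cM}(u,v)\le\alpha\lambda\, d_{G'}(u,v)$ for all $u,v\in V$ with $d_{G'}(u,v)\le D/2$.
\end{lem}
\begin{proof}
Take a shortest path from $u$ to $v$ in $G'$, and let $d$ be its length. If it avoids $F$, then $\cL$ alone gives the bound. Otherwise, the edges of $F$ cut it into segments that lie in $G$. Replace each segment by two walks of $\cL$ that meet at a common hub and are together at most $\alpha$ times as long.

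Let $P\in\cL^+(u)$ be the first of these walks and $P'\in\cL^-(v)$ the last. All the others belong to labels of vertices in $T$, so they are edges of $B$. Hence the hub $x$ of $P$ and the hub $y$ of $P'$ are portals, and
\[ |P|+d_B(x,y)+|P'|\le\alpha d\le D. \]
By accuracy, $\cM^+(x)$ and $\cM^-(y)$ contain walks with a common hub and total length at most $\lambda\, d_B(x,y)$. Extending them by $P$ and $P'$ gives total length at most $\alpha\lambda d\le2nW$, so neither walk is discarded.
\end{proof}

\subsection{Piece graphs}

To avoid confusion with $G'$, we speak of nodes and arcs in the following graph.

\begin{defn}
A \emph{$\Delta$-piece graph} is a digraph $H$ with the following data. Each node $p$ carries a walk $P_p$ in $G'$ of length at most $\Delta$, its \emph{piece}. Each arc $(p,p')$ carries a walk $P_{pp'}$ in $G'$ with at most one edge, from the last vertex of $P_p$ to the first vertex of $P_{p'}$. For a directed walk $R$ in $H$, we write $P_R$ for the concatenation of the walks carried by its nodes and arcs.
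\end{defn}

\begin{defn}
A \emph{$\Delta$-test} is a deterministic procedure that takes $u,v\in V$ and either fails or returns a walk from $u$ to $v$ in $G'$ of length at most $4\Delta$. It must not fail if $d_{G'}(u,v)\le2\Delta$.
\end{defn}

The next lemma is the only place where the excluded minor is used.

\begin{lem}[Few pieces]\label{lem:hops}
Let $H$ be a $\Delta$-piece graph with $N$ nodes and arcs in total, where $0<\Delta\le nW$. Let every portal be a node of $H$ that carries its trivial walk. Let a $\Delta$-test with running time $q'$ and an integer $\eta\ge1$ be given, and write $\chi:=t\eta\log(nWN)$.

In time $Nq'\chi^{O(1)}$ we can compute a portal labeling $\cM$ with $\chi^{O(1)}$ walks per label, each of length at most $(\eta+6)\Delta$, that has the following property. Fix a directed walk $R$ in $H$ from a portal $x$ to a portal $y$, with at most $\eta$ nodes and $|P_R|\le\eta\Delta$. Then, with high probability,
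\[ d_\cM(x,y)\le|P_R|+11\Delta. \]
The bounds on time and size hold even if the test fails when it should not.
\end{lem}

\subsection{Doubling the scale}

\begin{proof}[Proof of Lemma~\ref{lem:extend}]
Set
\[ J:=\lceil\log(2nW)\rceil,\qquad h:=\lceil22(J+1)/\zeta\rceil,\qquad \eta:=2h+11,\qquad \lambda_j:=1+\frac{22(j+1)}{h}. \]
Note that $h\ge22$, and that $\lambda_j\le1+\zeta\le2$ for $j\le J$. For $j=-1,0,\dots,J$ we construct a portal labeling $\cM_j$ that is $(\lambda_j,2^j)$-accurate. Since $2^J/2\ge nW$, Lemma~\ref{lem:compose} then shows that $\cL*\cM_J$ has stretch $\alpha(1+\zeta)$. This is the labeling that we return.

For $\cM_{-1}$ we take the trivial walks. This is accurate because distinct portals have distance at least $1$. Now let $j\ge0$, $D:=2^j$ and $\Delta:=D/h$, and assume that $\cM_{j-1}$ is $(\lambda_{j-1},D/2)$-accurate.

\paragraph{The test.}
By Lemma~\ref{lem:compose}, the labeling $\cL*\cM_{j-1}$ approximates all distances up to $D/4$ in $G'$ within a factor $2$. We have $2\Delta\le D/4$. We thus obtain a $\Delta$-test by querying this labeling and returning the resulting walk if its length is at most $4\Delta$.

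\paragraph{The piece graph.}
Collect all walks of length at most $2D$ that are edges of $B$ or belong to $\cM_{j-1}$. For each portal and each endpoint of a collected walk, create one \emph{vertex node} that carries the trivial walk.

Cut each collected walk $P$ greedily. Its longest prefix of length at most $\Delta$ becomes a new node, the next edge becomes the arc to the following node, and we continue with the rest. A piece and the edge after it have total length more than $\Delta$, so we create at most $|P|/\Delta+1\le2h+1$ nodes. Join the first and the last of them to the vertex nodes of the endpoints of $P$, by arcs that carry trivial walks and are directed like $P$. Call the resulting graph $H$.

We apply Lemma~\ref{lem:hops} to $H$, the test and $\eta$. Adding the resulting walks to $\cM_{j-1}$ gives $\cM_j$.

\paragraph{Accuracy.}
Pairs of portals with $d_B(x,y)\le D/2$ are served by $\cM_{j-1}$. Let $d:=d_B(x,y)$ lie in $(D/2,D]$. A shortest path in $B$ consists of a prefix of length at most $D/2$, one edge, and a suffix of length at most $D/2$. Replace the prefix and the suffix by two walks of $\cM_{j-1}$ each. We obtain five consecutive walks from $x$ to $y$ of total length at most $\lambda_{j-1}d\le2D$.

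All five were collected. They correspond to a directed walk $R$ in $H$ with six vertex nodes and at most $2D/\Delta+5$ other nodes. So $R$ has at most $\eta$ nodes, and $|P_R|\le2h\Delta\le\eta\Delta$. With high probability,
\[ d_{\cM_j}(x,y)\le\lambda_{j-1}d+11D/h\le(\lambda_{j-1}+22/h)\,d=\lambda_j d. \]
We take a union bound over at most $n^2$ pairs and $J+1$ scales.

\paragraph{Running time.}
Each set in a label has at most $n$ walks, so $H$ has size $O(hn^2)$ at every scale. Hence $\chi=\kappa_\zeta^{O(1)}$, with an exponent that does not depend on $j$. Each scale adds $\kappa_\zeta^{O(1)}$ walks of length $O(D)$ to each label. All $\cM_j$ therefore have $\kappa_\zeta^{O(1)}$ walks per label. It follows that the test and the final labeling take time $q\kappa_\zeta^{O(1)}$ per call, and that $H$ has size $|F|q\kappa_\zeta^{O(1)}$. By Lemma~\ref{lem:hops}, all scales together take time $|F|q^2\kappa_\zeta^{O(1)}$. None of these bounds uses accuracy.
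\end{proof}

\section{Labels for Paths with Few Pieces}\label{sec:hops}

It remains to prove Lemma~\ref{lem:hops}. We first explain how to reroute a piece along another piece that it intersects. We then choose the pieces that will carry hubs, show that few of them suffice, and compute the labels.

\subsection{Catching a piece}

Let $Q$ be a piece, with vertices $Q[0],\dots,Q[k]$ in this order. Let $p$ be a node whose piece starts at $u$ and ends at $v$.

If the test succeeds on $(u,Q[k])$, we find by binary search a position $a(p)$ such that the test succeeds on $(u,Q[a(p)])$, and either $a(p)=0$ or the test fails on $(u,Q[a(p)-1])$. Symmetrically, if the test succeeds on $(Q[0],v)$, we find a position $b(p)$ such that the test succeeds on $(Q[b(p)],v)$, and either $b(p)=k$ or the test fails on $(Q[b(p)+1],v)$. Neither search requires the outcomes to be monotone. Together they make $O(\log(nW))$ calls.

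We say that $Q$ \emph{catches} $p$ if both positions exist and $a(p)\le b(p)$. In that case we know an \emph{entry walk} from $u$ to $Q[a(p)]$ and an \emph{exit walk} from $Q[b(p)]$ to $v$, each of length at most $4\Delta$.

\begin{lem}\label{lem:catch}
If $P_p$ and $Q$ share a vertex, then $Q$ catches $p$.
\end{lem}
\begin{proof}
Let $Q[z]$ lie on $P_p$. For each $z'\ge z$, following first $P_p$ and then $Q$ shows that $d_{G'}(u,Q[z'])\le2\Delta$. So the test succeeds on all these pairs. Hence $a(p)$ exists and $a(p)\le z$. Symmetrically, $b(p)$ exists and $b(p)\ge z$.
\end{proof}

\subsection{Choosing the pieces that carry hubs}

We use the parameters
\[ \rho:=t(\lfloor\log N\rfloor+1),\qquad \beta:=\frac1{4\eta\rho},\qquad \theta:=\frac1{(\Lambda+1)t^4},\qquad s:=\Bigl\lceil\frac{\ln(4N\rho)}{\theta}\Bigr\rceil, \]
where $\Lambda$ is the depth in Lemma~\ref{lem:ldd} for $N$ and $\beta$. The numbers $\rho$, $\Lambda$ and $s$ are all $\chi^{O(1)}$. Algorithm~\ref{alg:choose} works on a copy of $H$, whose arc directions it ignores.

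\begin{algorithm}[h]
\caption{Choosing pairs $(C,Q)$ of a node set and a piece.}\label{alg:choose}
\begin{algorithmic}[1]
\For{each of $\rho$ rounds}
\State Partition the remaining graph by Lemma~\ref{lem:ldd} with parameter $\beta$
\State Delete all arcs between different clusters\label{line:cut}
\For{each cluster $C$}
\State Draw $s$ nodes of $C$ independently and uniformly at random
\State Let $\mathcal{Q}_C$ be the set of pieces on the tree paths from the root of $C$ to these nodes
\State Record the pair $(C,Q)$ for each $Q\in\mathcal{Q}_C$
\State Delete all nodes of $C$ that are caught by some $Q\in\mathcal{Q}_C$
\EndFor
\EndFor
\end{algorithmic}
\end{algorithm}

Clusters are connected, and arcs between clusters are deleted. So each cluster after the first round lies within one cluster of the previous round. Each node belongs to at most $\rho s(\Lambda+1)=\chi^{O(1)}$ recorded pairs. The algorithm therefore takes time $Nq'\chi^{O(1)}$.

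For a node $v$ of a cluster $C$, let $A_C(v)\subseteq V$ be the set of all vertices of the pieces on the tree path from the root of $C$ to $v$. This set is the union of at most $\Lambda+1$ pieces. It is connected in the underlying undirected graph of $G'$, since consecutive pieces share a vertex or are joined by an edge.

Call a node $p\in C$ \emph{heavy} if $P_p$ meets $A_C(v)$ for at least $\theta|C|$ nodes $v\in C$. Call a run of the algorithm \emph{good} if, in every round, all heavy nodes are deleted.

\begin{lem}\label{lem:good}
A run is good with probability at least $3/4$.
\end{lem}
\begin{proof}
Condition on everything up to the partition of some round, and let $p\in C$ be heavy. If $P_p$ meets $A_C(v)$ for a drawn node $v$, then it shares a vertex with a piece in $\mathcal{Q}_C$, and $p$ is deleted by Lemma~\ref{lem:catch}. So $p$ survives with probability at most $(1-\theta)^s\le1/(4N\rho)$. Sum over all nodes and rounds.
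\end{proof}

\subsection{Progress from the excluded minor}

\begin{lem}\label{lem:progress}
In a good run, let $C_1\supseteq C_2\supseteq\dots\supseteq C_t$ be clusters of $t$ consecutive rounds. Then $|C_t|<|C_1|/2$.
\end{lem}
\begin{proof}
Suppose that $|C_t|\ge|C_1|/2$. We construct a $K_t$ minor in $G'$.

\paragraph{Choosing paths.}
For each unordered pair $\{i,j\}$ of distinct indices in $\{1,\dots,t\}$, draw a node $v_{ij}=v_{ji}$ from $C_t$, uniformly and independently. Put $A_{ij}:=A_{C_i}(v_{ij})$. The sets $A_{ij}$ and $A_{ji}$ intersect, since both contain the piece of $v_{ij}$. We claim that, for some outcome,
\begin{equation}\label{eq:disjoint}
A_{ii'}\cap A_{jj'}=\emptyset\qquad\text{whenever } i\ne j\text{ and }\{i,i'\}\ne\{j,j'\}.
\end{equation}

Fix such indices with $i<j$, and condition on $v_{jj'}$. The set $A_{jj'}$ is the union of at most $\Lambda+1$ pieces of nodes in $C_j$. These nodes survived the round of $C_i$, so they were not heavy in it. Hence $A_{jj'}$ meets $A_{C_i}(v)$ for fewer than
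\[ (\Lambda+1)\,\theta\,|C_i|\le 2|C_t|/t^4 \]
nodes $v\in C_i$. The node $v_{ii'}$ is independent of $v_{jj'}$, so the two sets intersect with probability less than $2/t^4$. There are fewer than $t^4/2$ choices of indices with $i<j$. This proves the claim, and we fix an outcome that satisfies~\eqref{eq:disjoint}.

\paragraph{Building the minor.}
Let $c_i$ be the first vertex of the piece at the root of $C_i$. It lies in $A_{ij}$ for every $j\neq i$. It does not lie in $A_{ji}$. Indeed, since $t\ge3$ there is an index $i'\notin\{i,j\}$, and $A_{ii'}$ contains $c_i$ and is disjoint from $A_{ji}$ by~\eqref{eq:disjoint}.

For $i<j$, let $A'_{ij}$ be the connected component of $A_{ij}\setminus A_{ji}$ that contains $c_i$. Since $A_{ij}$ is connected and meets $A_{ji}$, the set $A'_{ij}$ is adjacent to $A_{ji}$. Define
\[ Z_i:=\bigcup_{j>i}A'_{ij}\ \cup\ \bigcup_{j<i}A_{ij}. \]
Each $Z_i$ is a union of connected sets that contain $c_i$, so it is connected. Let $i<j$. By~\eqref{eq:disjoint}, the only parts of $Z_i$ and $Z_j$ that could intersect are $A'_{ij}$ and $A_{ji}$. These two sets are disjoint and adjacent. Hence $Z_1,\dots,Z_t$ form a $K_t$ minor of $G'$, a contradiction.
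\end{proof}

\begin{lem}\label{lem:serve}
Fix a directed walk $R$ in $H$ with at most $\eta$ nodes. With probability at least $1/2$, Algorithm~\ref{alg:choose} records a pair $(C,Q)$ such that all nodes of $R$ lie in $C$ and $Q$ catches one of them.
\end{lem}
\begin{proof}
A good run deletes every node. Otherwise, consider the nested clusters of a node that is never deleted. By Lemma~\ref{lem:progress}, applied to each block of $t$ rounds, its last cluster would have size less than $N/2^{\rho/t}<1$.

Call $R$ \emph{intact} as long as none of its nodes and arcs is deleted. If $R$ is intact at the start of a round, then Line~\ref{line:cut} deletes one of its arcs with probability at most $\eta\beta=1/(4\rho)$. Together with Lemma~\ref{lem:good}, it follows that with probability at least $1/2$ the run is good and Line~\ref{line:cut} never destroys an intact $R$. In this case, consider the first round that deletes a node of $R$. After the partition of this round, $R$ is still intact and thus lies in one cluster $C$. The deleted node is caught by a piece in $\mathcal{Q}_C$.
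\end{proof}

\subsection{Computing the labels}

\begin{proof}[Proof of Lemma~\ref{lem:hops}]
We run Algorithm~\ref{alg:choose} independently $O(\log(nW))$ times. For each recorded pair $(C,Q)$, we add walks to the labels of the portals in $C$ as follows. Let $H[C]$ be the subgraph induced by $C$, now with its arc directions. Let $Q$ have positions $0,\dots,k$.

\paragraph{Walks to $Q$.}
Put $\gamma:=\Delta/\eta$, and give each arc the positive integer weight
\[ w(p,p'):=\bigl\lfloor(|P_p|+|P_{pp'}|)/\gamma\bigr\rfloor+1. \]
Set $a(p):=\infty$ for the nodes that $Q$ does not catch. For $p\in C$ and $0\le j\le\eta^2+\eta$, let $f(p,j)$ be the least value $a(p')$ over all nodes $p'$ that $p$ reaches in $H[C]$ with total weight at most $j$. We compute these values for increasing $j$ by
\[ f(p,j)=\min\Bigl\{a(p),\ \min_{(p,p')\in H[C],\ w(p,p')\le j} f\bigl(p',\,j-w(p,p')\bigr)\Bigr\}. \]
With each finite value we store a walk from the first vertex of $P_p$ to $Q[f(p,j)]$. If the first term attains the minimum, this is the entry walk of $p$. Otherwise it is $P_p\circ P_{pp'}$, followed by the walk stored for $(p',j-w(p,p'))$. By induction, the stored walk has length at most $j\gamma+4\Delta$.

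\paragraph{Walks from $Q$.}
We repeat this with all walks and arcs reversed. An arc $(p',p)$ now has weight $\lfloor(|P_{p'p}|+|P_p|)/\gamma\rfloor+1$. We obtain the largest value $g(p,j)$ of $b(p')$ over all caught nodes $p'$ that reach $p$ in $H[C]$ with weight at most $j$. If it exists, we also obtain a walk of length at most $j\gamma+4\Delta$ from $Q[g(p,j)]$ to the last vertex of $P_p$.

\paragraph{Hubs on $Q$.}
Let $i$ range over $0,\dots,\lceil\log(k+1)\rceil$. For a position $z$, define
\[ \mathrm{up}(z):=\{2^i\lceil z/2^i\rceil\}_i\cap[0,k],\qquad \mathrm{down}(z):=\{2^i\lfloor z/2^i\rfloor\}_i. \]
For $z\le z'$, the sets $\mathrm{up}(z)$ and $\mathrm{down}(z')$ share a position in $[z,z']$. To see this, take the largest $i$ in the range for which $[z,z']$ contains a multiple of $2^i$. This multiple is unique, so it lies in both sets.

For each portal $x\in C$ and each $j$ with finite $f(x,j)$, we extend the stored walk along $Q$ to every position in $\mathrm{up}(f(x,j))$. We add these walks to $\cM^+(x)$. Symmetrically, we prolong the walk stored for $g(x,j)$ backwards along $Q$ to every position in $\mathrm{down}(g(x,j))$, and add the results to $\cM^-(x)$. All these walks have length at most $(\eta^2+\eta)\gamma+5\Delta=(\eta+6)\Delta$.

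\paragraph{Correctness.}
Let $R$ be a walk from $x$ to $y$ as in the lemma. By Lemma~\ref{lem:serve}, with high probability some run records a pair $(C,Q)$ such that $R$ lies in $H[C]$ and $Q$ catches a node $p$ of $R$. Let $\ell_1$ and $\ell_2$ be the lengths of the parts of $P_R$ before and after this occurrence of $P_p$.

The prefix of $R$ that ends at $p$ has fewer than $\eta$ arcs. Its weight $j_1$ thus satisfies $j_1\le\ell_1/\gamma+\eta\le\eta^2+\eta$. Hence $f(x,j_1)\le a(p)$, and the stored walk has length at most $j_1\gamma+4\Delta\le\ell_1+5\Delta$. Symmetrically, there is a $j_2$ with $g(y,j_2)\ge b(p)$ whose stored walk has length at most $\ell_2+5\Delta$. Since $a(p)\le b(p)$, the two walks are extended to a common hub on $Q$, and the extensions have total length at most $|Q|\le\Delta$. Therefore
\[ d_\cM(x,y)\le\ell_1+\ell_2+11\Delta\le|P_R|+11\Delta. \]

\paragraph{Running time.}
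A recorded pair adds $O(\eta^2\log(nW))$ walks to the label of each portal in $C$. Processing it takes time $q'\chi^{O(1)}$ per node and arc of $H[C]$. Over all runs, each node, and thus each arc, belongs to $\chi^{O(1)}$ recorded pairs. This gives the bounds on time and size, whatever the outcomes of the test are.
\end{proof}

\section{Conclusion}

We have shown that approximate distances in minor-free digraphs admit hub labels of polylogarithmic size, and that such labels can be extended to a batch of new edges at almost no cost beyond the size of the batch. This gives subpolynomial time per operation in the offline and incremental settings. The sparse graphs in the recursion never need a structure of their own. It is enough that their edges are realized by walks in a minor-free graph.

Three questions remain. (1) Can unannounced deletions be handled in subpolynomial time? A single deletion may destroy many stored walks, and we do not know how to repair them quickly. (2) Can the time per operation be made polylogarithmic? Our overhead comes from composing one label per level of the recursion. (3) Can the choice of hubs be made deterministic in near-linear time?

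\begin{thebibliography}{CGHPS20}
\small

\bibitem[AD16]{AD16} A.~Abboud and S.~Dahlgaard. Popular conjectures as a barrier for dynamic planar graph algorithms. \emph{FOCS}, 2016.

\bibitem[AG06]{AG06} I.~Abraham and C.~Gavoille. Object location using path separators. \emph{PODC}, 2006.

\bibitem[AST90]{AST90} N.~Alon, P.~Seymour, and R.~Thomas. A separator theorem for nonplanar graphs. \emph{J. Amer. Math. Soc.}, 1990.

\bibitem[Bar96]{Bar96} Y.~Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. \emph{FOCS}, 1996.

\bibitem[BKN21]{BKN21} K.~Bringmann, M.~K\"unnemann, and A.~Nusser. Discrete Fr\'echet distance under translation: Conditional hardness and an improved algorithm. \emph{ACM Trans. Algorithms}, 2021. arXiv:1810.10982.

\bibitem[BLR10]{BLR10} P.~Biswal, J.~R. Lee, and S.~Rao. Eigenvalue bounds, spectral partitioning, and metrical deformations via flows. \emph{J. ACM}, 2010.

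\bibitem[CGHPS20]{CGHPS20} L.~Chen, G.~Goranci, M.~Henzinger, R.~Peng, and T.~Saranurak. Fast dynamic cuts, distances and effective resistances via vertex sparsifiers. \emph{FOCS}, 2020.

\bibitem[CHKZ03]{CHKZ03} E.~Cohen, E.~Halperin, H.~Kaplan, and U.~Zwick. Reachability and distance queries via 2-hop labels. \emph{SIAM J. Comput.}, 2003.

\bibitem[Chu26]{Chu26} N.~Chukhin. Exhaustive search is hard to beat in constant depth for Hyperclique and Orthogonal Vectors. arXiv:2611.06231, 2026.

\bibitem[CKT22]{CKT22} H.-C. Chang, R.~Krauthgamer, and Z.~Tan. Almost-linear $\eps$-emulators for planar graphs. \emph{STOC}, 2022.

\bibitem[Coh00]{Coh00} E.~Cohen. Polylog-time and near-linear work approximation scheme for undirected shortest paths. \emph{J. ACM}, 2000.

\bibitem[DPW22]{DPW22} D.~Das, M.~Probst Gutenberg, and C.~Wulff-Nilsen. A near-optimal offline algorithm for dynamic all-pairs shortest paths in planar digraphs. \emph{SODA}, 2022. arXiv:2606.01809.

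\bibitem[DS07]{DS07} K.~Diks and P.~Sankowski. Dynamic plane transitive closure. \emph{ESA}, 2007.

\bibitem[DSST89]{DSST89} J.~R. Driscoll, N.~Sarnak, D.~D. Sleator, and R.~E. Tarjan. Making data structures persistent. \emph{J. Comput. Syst. Sci.}, 1989.

\bibitem[Epp94]{Epp94} D.~Eppstein. Offline algorithms for dynamic minimum spanning tree problems. \emph{J. Algorithms}, 1994.

\bibitem[FGPP24]{FGPP24} A.~Filtser, G.~Goranci, N.~Patel, and M.~Probst Gutenberg. Near-optimal $(1+\eps)$-approximate fully-dynamic all-pairs shortest paths in planar graphs. \emph{FOCS}, 2024.

\bibitem[FR06]{FR06} J.~Fakcharoenphol and S.~Rao. Planar graphs, negative weight edges, shortest paths, and near linear time. \emph{J. Comput. Syst. Sci.}, 2006.

\bibitem[GHP20]{GHP20} G.~Goranci, M.~Henzinger, and P.~Peng. Improved guarantees for vertex sparsification in planar graphs. \emph{SIAM J. Discrete Math.}, 2020. arXiv:1702.01136.

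\bibitem[KPR93]{KPR93} P.~Klein, S.~Plotkin, and S.~Rao. Excluded minors, network decomposition, and multicommodity flow. \emph{STOC}, 1993.

\bibitem[KW26]{KW26} A.~Karczmarz and M.~W{\l}odarczyk. Breaking two barriers for dynamic planar reachability. arXiv:2610.13473, 2026.

\bibitem[KZ25]{KZ25} A.~Karczmarz and D.~W. Zheng. Subquadratic algorithms in minor-free digraphs: (weighted) distance oracles, decremental reachability, and more. \emph{SODA}, 2025.

\bibitem[Lee17]{Lee17} J.~R. Lee. Separators in region intersection graphs. \emph{ITCS}, 2017.

\bibitem[LW24]{LW24} H.~Le and C.~Wulff-Nilsen. VC set systems in minor-free (di)graphs and applications. \emph{SODA}, 2024.

\bibitem[Sub93]{Sub93} S.~Subramanian. A fully dynamic data structure for reachability in planar digraphs. \emph{ESA}, 1993.

\bibitem[Tho04]{Tho04} M.~Thorup. Compact oracles for reachability and approximate distances in planar digraphs. \emph{J. ACM}, 2004.

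\end{thebibliography}

\end{document}
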